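\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Polynomial integrals for 1.5 degrees of freedom]
{Polynomial integrals of all degrees\\ for systems with one and a half degrees of freedom via a reduction of the Benney chain}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We solve the problem of polynomial in momentum integrals for the Hamiltonian $p^2/2+u(x,t)$ with a smooth periodic potential. If such an integral exists, of whatever degree, then the force is a traveling wave. Periodicity in time is not needed: it is enough that the force be bounded. The result follows from a Liouville type theorem for the quasi-linear system on the coefficients of the integral, the dispersionless Lax reduction of the Benney chain. We show that all its bounded smooth solutions on the cylinder are stationary, with no assumption on the type of the system or on the multiplicities of its eigenvalues. We also obtain a blow up theorem for hyperbolic periodic initial data which does not require genuine nonlinearity.
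\end{abstract}

\maketitle

\section{Introduction}

Let $u(x,t)$ be a real function on the cylinder $S^1\times\R$, where $S^1=\R/\mathbb{Z}$, and consider the Hamiltonian $H=p^2/2+u(x,t)$. A function $F(p,x,t)$ is an integral of its flow if
\begin{equation}\label{int}
 F_t+pF_x-u_xF_p=0 .
\end{equation}
We call $F$ a polynomial integral of degree $n$ if $F=\sum_{k=0}^n a_k(x,t)p^k$, where the $a_k$ are real functions on the cylinder and $a_n\not\equiv0$. The potential and the coefficients are always assumed $C^\infty$-smooth. There is one obvious family of examples. If
\begin{equation}\label{wave}
 u=V(x-\mu t)+b(t),
\end{equation}
then the energy in the moving frame,
$$
 E=\tfrac12(p-\mu)^2+V(x-\mu t),
$$
is conserved. The question whether there are other periodic examples goes back to Kozlov \cite{K}, who treated trigonometric polynomials. It was put forward by Bialy \cite{B09} as the polynomial case of an analog of Birkhoff's conjecture on integrable billiards.

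After a normalization, recalled in Section 6, one has
\begin{equation}\label{norm}
 F=p^n+a_{n-2}p^{n-2}+\dots+a_0,\qquad a_{n-2}=nu,\qquad n\geq2,
\end{equation}
and \eqref{int} becomes a quasi-linear system $U_t+A(U)U_x=0$ on the vector $U=(a_0,\dots,a_{n-2})$:
\begin{equation}\label{sys}
 (a_k)_t+(a_{k-1})_x-\frac{k+1}{n}\,a_{k+1}(a_{n-2})_x=0,\qquad 0\leq k\leq n-2,
\end{equation}
where $a_{-1}=a_{n-1}=0$. This is the dispersionless Lax reduction of the Benney chain. The eigenvalues of $A(U)$ are the critical points of the polynomial $F$, and the critical values are Riemann invariants (see \cite{B09}).

For potentials and coefficients periodic in both variables, Bialy proved that there are no new examples of degree three \cite{B94} or four \cite{B09}. For $n=3$ the system \eqref{sys} is a $p$-system of mixed type, and it was studied on the cylinder in \cite{B13}. In higher degrees the known results require the type of the system to be the same at all points. The solutions are classified if no eigenvalue is ever real \cite{B97}, or if exactly one is real at every point and the eigenvalues can be chosen continuously \cite{BM17}. For strictly hyperbolic solutions the two extreme Riemann invariants are constant \cite{B09}. To our knowledge the problem remained open for every $n\geq5$, even in the strictly hyperbolic case. One difficulty is that the eigenvalues may collide and the type may change. The other, emphasized in \cite{BM17}, is that the intermediate eigenvalues are not genuinely nonlinear, so that the blow up argument of Lax \cite{L} does not apply to them.

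Our main result settles the problem in all degrees.

\begin{theorem}\label{T1}
Suppose that $u_x$ is bounded on $S^1\times\R$ and that $H$ has a polynomial integral $F$ of degree $n\geq1$. Then $u$ has the form \eqref{wave}. If $V$ is not constant, then $F$ is a polynomial in $E$ with constant coefficients.
\end{theorem}

Nothing is assumed here about the behavior of $F$ for large times. The theorem covers periodic, quasi-periodic and almost periodic forcing. In the classical setting it gives the following.

\begin{corollary}\label{C1}
Let $u$ be $1$-periodic in both variables. Then $H$ has a nonconstant polynomial integral if and only if $u$ has the form \eqref{wave} with rational $\mu$. If there is an integral of odd degree, then $u_x\equiv0$.
\end{corollary}

Theorem \ref{T1} is deduced from a statement about the system \eqref{sys}.

\begin{theorem}\label{T2}
Let $U$ be a bounded smooth solution of \eqref{sys}. Assume that one of the following holds:

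{\rm (a)} $U$ is defined on $S^1\times\R$;

{\rm (b)} $U$ is defined on $S^1\times[0,\infty)$, and all eigenvalues are real at $t=0$.

\noindent Then $U$ does not depend on $t$. More precisely, either $U$ is constant, or $u=u(x)$ and $F$ is a polynomial in $p^2/2+u(x)$ with constant coefficients.
\end{theorem}

No bound on the derivatives of $U$ is required. Case (b) bears on the question, also raised in \cite{B09}, whether hyperbolic periodic initial data can produce solutions which exist for all times.

\begin{corollary}\label{C2}
A smooth solution of \eqref{sys} on $S^1\times[0,\infty)$ which is strictly hyperbolic at every point does not depend on $t$. Further, consider strictly hyperbolic smooth periodic initial data for which any two consecutive Riemann invariants have disjoint ranges. Unless the data are stationary, the smooth solution has finite life span.
\end{corollary}

The last assertion applies, for instance, to all uniformly small perturbations of a strictly hyperbolic constant state.

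The proof has three ingredients. The first is the idea used by Bialy and Mironov \cite{BM11} for geodesic flows on the torus, which also appears in \cite{B09,BM17}. A critical value at a non-real critical point satisfies an elliptic equation and becomes real where ellipticity is lost, so it has to be constant. We give an integral form of this argument which allows arbitrary collisions of eigenvalues and needs no compactness.

The second ingredient is the use of this constancy for the \emph{real} eigenvalues. It implies that the polynomials $F(\cdot,x,t)$ along a real characteristic are related by conformal maps. This is a version of the Loewner equation, which was brought into the theory of Benney reductions by Gibbons and Tsarev \cite{GT}.

The third ingredient replaces genuine nonlinearity. A conservation law shows that a certain time average is real near the beginning of the curve $\im F=0$ which issues from a real critical point. We continue this identity analytically along the curve up to $p=\infty$, where it can hold for one such curve only.

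\section{Preparations}

In Sections 2--5 we fix a solution as in Theorem \ref{T2} and the corresponding polynomial \eqref{norm}. We write $q=(x,t)$, and in case (b) we consider points with $t>0$ unless stated otherwise. The variable $p$ is allowed to be complex. By a critical point at $q$ we mean a root $\lambda\in\C$ of $F_p(\cdot,q)$. Since $U$ is bounded, so are all critical points and critical values. By \eqref{int}, at a critical point
\begin{equation}\label{crit}
 F_t(\lambda,q)=-\lambda F_x(\lambda,q).
\end{equation}
We call a critical point \emph{active} if $F_x(\lambda,q)\neq0$. An important role is played by the rational function
\begin{equation}\label{R}
 R(p,q)=\frac{F_x(p,q)}{F_p(p,q)}=\frac{u_x(q)}{p}+O(p^{-2}),\qquad p\to\infty .
\end{equation}
Let $\Omega$ be the set of points near which the number of distinct critical points is constant.

\begin{lemma}\label{L1}
The set $\Omega$ is open and dense. Locally on $\Omega$ every critical point $\lambda(q)$ is a smooth function, and its critical value $r(q)=F(\lambda(q),q)$ satisfies
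\begin{equation}\label{dr}
 dr=F_x(\lambda,q)\,(dx-\lambda\,dt).
\end{equation}
For $q\in\Omega$ the poles of $R(\cdot,q)$ are exactly the active critical points.
\end{lemma}

\begin{proof}
The number of distinct roots is bounded and lower semicontinuous. It is therefore constant near a point where it attains its maximum over a given open set, and this proves density. On $\Omega$ the multiplicities are locally constant. A root of $F_p$ of multiplicity $m$ is a simple root of $\partial_p^mF$, so it is smooth, and \eqref{dr} follows from \eqref{crit}. Finally, write $F=r+(p-\lambda)^{m+1}G$ with a polynomial $G$ and differentiate in $x$. We see that $F_x-r_x$ is divisible by $(p-\lambda)^m$. So $\lambda$ is a pole of $R$ if and only if $r_x\neq0$.
\end{proof}

Formula \eqref{dr} holds, of course, near any simple critical point as well.

Next we describe the curves on which $F$ is real. The quotient $\im F(p,q)/\im p$ is a real polynomial in $\re p$ and $\im p$, and it equals $F_p$ on the real axis. Denote its zero set by $Z_q\subset\C$. Thus $Z_q$ consists of the real critical points and of the non-real points at which $F$ is real. Being a real algebraic set, it has finitely many connected components, and they are closed and arcwise connected. For a real critical point $\lambda$, the component containing $\lambda$ will be called the \emph{tree of $\lambda$}.

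For large $|p|$ we shall use the coordinate
\begin{equation}\label{k}
 k(p,q)=F(p,q)^{1/n}=p+O(1/p).
\end{equation}
Its domain and the error term are uniform in $q$, because $U$ is bounded.

\begin{lemma}\label{L2}
Let $\lambda$ be a real critical point at $q$. Then $\lambda$ is the only real point of its tree. If $\lambda$ is simple, the tree contains a regular real-analytic curve $\Sigma$ which leaves $\lambda$ vertically, stays in the upper half-plane, and tends to infinity along one of the curves $\arg k=\pi j/n$, $0<j<n$.
\end{lemma}

\begin{proof}
The function $\im F$ is harmonic and nonconstant, so its zero set contains no simple closed curve. If the tree had two real points, it would contain a simple arc with distinct real ends and no other real points. Together with a segment of the real axis this arc would form such a curve.

Near each of its points the set $\{\im F=0\}$ is a union of regular analytic arcs crossing at equal angles, and there is more than one arc only at critical points. At a simple real critical point there are two arcs, the real axis and an arc orthogonal to it. Follow the second one upwards, and go straight on at every crossing. The resulting curve returns neither to the real axis nor to a point already visited. After the last crossing $F$ is strictly monotone on it and it has no finite end point, so it tends to infinity. For large $|p|$ the equation $\im F=0$ reads $\im k^n=0$, and the rays $j=0$, $j=n$ belong to the real axis.
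\end{proof}

\section{Liouville theorem for complex Riemann invariants}

By \eqref{dr}, the critical value at a non-real critical point satisfies a Beltrami equation on $\Omega$. It is multivalued, however, and we know nothing about the complement of $\Omega$. For this reason we replace the maximum principle of \cite{BM11} by a Caccioppoli type estimate, summed over all critical points.

\begin{theorem}\label{T3}
Every active critical point is real.
\end{theorem}

\begin{proof}
Fix $\delta>0$ and define a $C^1$ function by
$$
 g(y)=\operatorname{sign}(y)\,\bigl(\max(|y|-\delta,0)\bigr)^2 .
$$
Let $\chi(t)$ be a smooth function with compact support in $\R$. We claim that
\begin{equation}\label{cacc}
 \iint\chi^2\sum_\lambda g'(\im F)\,\im\lambda\,|F_x|^2\,dx\,dt
 =2\iint\chi\chi'\sum_\lambda g(\im F)\,\re F_x\,dx\,dt .
\end{equation}
The integrals are taken over the domain of $U$. The sums run over the critical points with $\im\lambda>0$, counted with multiplicity, and $F$, $F_x$ are evaluated at $(\lambda,q)$. For bounded $p$ we have $|\im F|\leq C|\im p|$ uniformly in $q$. So only the critical points with $\im\lambda\geq\delta/C$ contribute, and both sums are continuous in $q$.

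To prove \eqref{cacc}, take by Sard's theorem a small regular value $\varepsilon\in\C$ of the map $(p,q)\mapsto F_p$. Put $F^\varepsilon=F-\varepsilon p$ and
$$
 S=\{(p,q):\ F_p(p,q)=\varepsilon,\ \im p>0\}.
$$
This is a smooth surface, on which $p$ is bounded and $dF^\varepsilon=F_x\,dx+F_t\,dt$. Since $F_p$ is holomorphic in $p$, the orientation of $S$ as a regular level set agrees with $dx\wedge dt$ wherever $F_{pp}\neq0$. At the remaining points $dx\wedge dt$ vanishes on $S$.

For small $\varepsilon$ the form $\chi^2g(\im F^\varepsilon)\,d\re F^\varepsilon$ has compact support in $S$. Indeed, it vanishes when $\im p$ is small. In case (b) it also vanishes near $t=0$, since there all roots of $F_p=\varepsilon$ are close to the real axis. By Stokes' theorem,
$$
 \int_S\chi^2g'(\im F^\varepsilon)\,d\im F^\varepsilon\wedge d\re F^\varepsilon
 +2\chi\chi'g(\im F^\varepsilon)\,dt\wedge d\re F^\varepsilon=0 .
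$$
The integrand is a multiple of $dx\wedge dt$. So the left side is the integral over $q$ of a sum over the roots of $F_p=\varepsilon$ in the upper half-plane, and these are simple for almost all $q$. Now let $\varepsilon\to0$. The roots converge to the critical points, with multiplicities. By \eqref{crit} the form $F_x\,dx+F_t\,dt$ converges to $\vartheta=F_x(dx-\lambda\,dt)$. Since
$$
 \im\vartheta\wedge\re\vartheta=\im\lambda\,|F_x|^2dx\wedge dt,\qquad
 dt\wedge\re\vartheta=-\re F_x\,dx\wedge dt,
$$
we obtain \eqref{cacc}.

For the contributing critical points the ratio $g^2/(g'\im\lambda)$ is bounded uniformly in $q$. By the Cauchy--Schwarz inequality, the left side of \eqref{cacc} is therefore at most $C_\delta\int\chi'^2dt$. Take $\chi(t)=\chi_0(t/L)$, where $\chi_0=1$ on $[-1,1]$, and let $L\to\infty$. We find that the nonnegative continuous sum on the left of \eqref{cacc} vanishes identically. As $\delta$ is arbitrary and $F$ has real coefficients, every active critical point has a real critical value.

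Suppose finally that some non-real critical point is active. Then the same is true at a nearby point of $\Omega$. By \eqref{dr} the critical value is there a local diffeomorphism onto an open subset of $\C$. It thus takes non-real values at active critical points, which is a contradiction.
\end{proof}

\begin{corollary}\label{C3}
For every $q$ the function $R(\cdot,q)$ has only real poles, and every active critical point is simple.
\end{corollary}

\begin{proof}
For $q\in\Omega$ the first claim follows from Lemma \ref{L1} and Theorem \ref{T3}. For an arbitrary $q_0$, surround a non-real critical point by a small circle. On this circle $R(\cdot,q)$ stays bounded as $q\to q_0$, $q\in\Omega$. By the maximum principle it stays bounded inside, so the singularity of $R(\cdot,q_0)$ is removable.

Now let $\lambda$ be an active critical point at $q_0$, of multiplicity $m\geq2$. It is real by Theorem \ref{T3}. Differentiating \eqref{int} in $p$ we get
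$$
 F_{pt}+\lambda F_{px}=-F_x\neq0\quad\text{at }(\lambda,q_0).
$$
Hence along the line $q_s=q_0+s(\lambda,1)$,
$$
 F_p(\lambda+z,q_s)=\alpha z^m+\beta s+O(|z|^{m+1}+|zs|+s^2),
$$
with real nonzero $\alpha,\beta$. Put $z=h\zeta$, $s=\pm h^m$, divide by $h^m$ and let $h\to+0$. The limit $\alpha\zeta^m\pm\beta$ has a non-real root for a suitable choice of the sign. By Hurwitz's theorem there are non-real critical points arbitrarily close to $(\lambda,q_0)$. They are active by continuity, contrary to Theorem \ref{T3}.
\end{proof}

\section{Real Riemann invariants}

Call a real number $c$ \emph{regular} if there is no real point $(p,q)$ with $F=c$ and $F_p=F_x=0$. The force is bounded on bounded time intervals, so the Hamiltonian flow gives diffeomorphisms of the $(p,x)$-cylinder which carry the functions $F(\cdot,\cdot,t)$ into each other. Hence it is enough to check regularity at a single time. The non-regular numbers thus form a compact set, which has measure zero by Sard's theorem.

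Let $\lambda_0$ be a real critical point at $q_0=(x_0,t_0)$ whose critical value $c_0$ is regular. Choose a closed interval $\Delta$ of regular numbers with center $c_0$, and put $\Pi=\Delta\times[t_0,\infty)$. At the real points of the set
$$
 \{F_p=0,\ F\in\Delta,\ t\geq t_0\}
$$
we have $F_x\neq0$, and hence $F_{pp}\neq0$ by Corollary \ref{C3}. The Jacobian of $(F,F_p)$ with respect to $(x,p)$ is therefore nonzero. So the map $(F,t)$ from this real set to $\Pi$ is a proper local diffeomorphism, that is, a covering. Take the sheet through $(\lambda_0,q_0)$ and lift $x$ to $\R$. We get smooth functions
$$
 p=\lambda(c,t),\qquad x=\xi(c,t),\qquad (c,t)\in\Pi,
$$
and we write $q(c,t)=(\xi(c,t),t)$. Differentiation of the identity $F=c$ gives
$$
 \xi_t=\lambda,\qquad \xi_c=1/F_x\neq0 .
$$
Thus the curves $t\mapsto q(c,t)$ are characteristics, and they foliate a strip in the $(x,t)$-plane. This strip has bounded width:
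\begin{equation}\label{width}
 |\xi(c,t)-\xi(c_0,t)|<n .
\end{equation}
Otherwise $n$ different values of $c$ would give the same point of the cylinder, and a polynomial of degree $n$ would have $n$ different critical values.

\begin{theorem}\label{T4}
The tree of $\lambda_0$ contains all sufficiently distant points of the curve $\arg k(\cdot,q_0)=\pi/2$. Moreover,
$$
 \frac1T\int_{t_0}^{t_0+T}\lambda(c_0,t)\,dt\to0
$$
along some sequence $T\to\infty$.
\end{theorem}

For the proof we consider, along each characteristic of the strip, the following equation in the complex $p$-plane:
\begin{equation}\label{ode}
 \frac{dp}{dt}=w(p,c,t):=\bigl(p-\lambda(c,t)\bigr)R\bigl(p,q(c,t)\bigr)-u_x\bigl(q(c,t)\bigr).
\end{equation}
Let $D$ be obtained from $\C\times\Pi$ by removing the real critical points other than $\lambda(c,t)$. It is open, since $\lambda(c,t)$ is simple. By Corollary \ref{C3} the function $w$ is holomorphic in $p$ everywhere in $D$. Cauchy's formula on small circles where $F_p\neq0$ shows that it is smooth on $D$ in all variables. Along a solution of \eqref{ode},
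$$
 \frac{d}{dt}F=(p-\lambda)F_x-u_xF_p+\lambda F_x+F_t=0
$$
by \eqref{int}. So the flow of \eqref{ode} consists of conformal maps which preserve $F$. In particular it takes critical points to critical points and non-critical points to non-critical ones, and $p=\lambda(c,t)$ is a solution. Since $w$ is real for real $p$, non-real points remain non-real. Since $U$ is bounded, every solution is bounded in terms of its value of $|F|$ alone.

\begin{lemma}\label{L3}
Suppose that $z$ lies on the tree of $\lambda(c,t_0)$, or that $F(z,q(c,t_0))$ is not real. Then the solution of \eqref{ode} with $p(t_0)=z$ exists for all $t\geq t_0$.
\end{lemma}

\begin{proof}
In the second case the solution is bounded and stays away from the real axis, so the claim is clear.

In the first case we omit $c$ from the notation. Join $\lambda(t_0)$ to $z$ by a compact arc $Y$ in the tree. Let $t_1>t_0$ be the supremum of the times up to which all solutions starting on $Y$ exist, and suppose $t_1<\infty$. For $t<t_1$ the image $Y_t$ of $Y$ is a connected subset of $Z_{q(t)}$. It contains $\lambda(t)$ and lies in a fixed closed disc $B$.

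Split $Z_{q(t_1)}\cap B$ into two disjoint compact sets: the part $K_1$ which lies on the tree of $\lambda(t_1)$, and the remainder $K_2$. Choose disjoint open neighborhoods $N_1$, $N_2$ of these sets. By Lemma \ref{L2} the only real point of $K_1$ is $\lambda(t_1)$. So we may take $N_1$ bounded and so small that $w$ is defined on $\overline{N}_1$ for all $t$ near $t_1$.

For such $t$ the set $Z_{q(t)}\cap B$ is contained in $N_1\cup N_2$, and $\lambda(t)\in N_1$. As $Y_t$ is connected, it lies in $N_1$. Hence, as $t\to t_1$, all the solutions stay in one compact subset of $D$, and they extend beyond $t_1$ by a common time. This contradicts the choice of $t_1$.
\end{proof}

Let $\Sigma$ be the curve of Lemma \ref{L2} for $\lambda_0$. Let $N$ be the open upper half-plane from which all components of $Z_{q_0}$, except the tree of $\lambda_0$, are removed. This is an open set containing $\Sigma\setminus\{\lambda_0\}$. For $z\in N$ denote by $Q(z,t)$ the solution of \eqref{ode} with $c=c_0$ and $Q(z,t_0)=z$. By Lemma \ref{L3} it exists for all $t\geq t_0$. It is holomorphic in $z$, and it is bounded on compact subsets of $N$ uniformly in $t$.

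\begin{lemma}\label{L4}
For all $z\in\Sigma\setminus\{\lambda_0\}$ close to $\lambda_0$ the integral
$$
 \int_{t_0}^{t_0+T}\im\bigl(Q(z,t)-\lambda(c_0,t)\bigr)^2dt
$$
is a bounded function of $T>0$.
\end{lemma}

\begin{proof}
Put $c_1=F(z,q_0)$. This is a real number close to $c_0$, and
$$
 (c_1-c_0)F_{pp}(\lambda_0,q_0)<0 .
$$
Let $c$ vary between $c_0$ and $c_1$. By the Morse lemma with a parameter, the equation $F(p,q(c,t_0))=c_1$ has a unique root $z(c)$ near $\lambda_0$ with $\im z(c)\geq0$. This root is continuous in $c$ and lies on the tree of $\lambda(c,t_0)$. It is simple for $c\neq c_1$, and $z(c_0)=z$, $z(c_1)=\lambda(c_1,t_0)$.

Using Lemma \ref{L3}, solve \eqref{ode} along each characteristic with the initial value $z(c)$. We obtain a bounded continuous function $P(x,t)$ on the closed strip between the characteristics $c_0$ and $c_1$, and $F(P,x,t)=c_1$. On the first side of the strip $P=Q(z,t)$. On the second side $P=\lambda(c_1,t)$ is real.

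Away from the second side $P$ is a simple root, so it is smooth. Substituting $F_t=-F_pP_t$ and $F_x=-F_pP_x$ into \eqref{int}, we get the well known conservation law $P_t+(P^2/2+u)_x=0$. The potential drops out of its imaginary part:
$$
 (\im P)_t+\tfrac12\bigl(\im (P^2)\bigr)_x=0 .
$$
Integrate this over the part of the strip between the characteristics $c_0$ and $c$, and let $c\to c_1$. The flux through a characteristic is
$$
 \tfrac12\im (P^2)-\lambda\im P=\tfrac12\im\bigl((P-\lambda)^2\bigr),
$$
and it vanishes on the second side. Therefore
$$
 \frac12\int_{t_0}^{t_0+T}\im\bigl(Q(z,t)-\lambda(c_0,t)\bigr)^2dt
 =\left[\int_{\xi(c_0,t)}^{\xi(c_1,t)}\im P\,dx\right]_{t=t_0}^{t=t_0+T}.
$$
The right side is bounded by \eqref{width}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
By Montel's theorem there is a sequence $T\to\infty$ along which the limits
$$
 J(z)=\lim\frac1T\int_{t_0}^{t_0+T}\bigl(Q(z,t)-\lambda(c_0,t)\bigr)^2dt,\qquad
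 \nu=\lim\frac1T\int_{t_0}^{t_0+T}\lambda(c_0,t)\,dt
$$
exist and $J$ is holomorphic in $N$. By Lemma \ref{L4}, $\im J$ vanishes on an initial piece of $\Sigma$. Since $\Sigma$ is an analytic curve, $\im J$ vanishes on all of $\Sigma\setminus\{\lambda_0\}$.

Now let $z\in\Sigma$ be large, so that $\kappa:=k(z,q_0)=\rho e^{i\pi j/n}$ with large $\rho$ and fixed $j$, $0<j<n$. The function $t\mapsto k(Q(z,t),q(c_0,t))$ is continuous and its $n$-th power is constant, so it equals $\kappa$. By \eqref{k} we have $Q(z,t)=\kappa+O(1/\rho)$ uniformly in $t$. Hence $J(z)=\kappa^2-2\nu\kappa+O(1)$, and
$$
 0=\im J(z)=\rho^2\sin\frac{2\pi j}{n}-2\nu\rho\sin\frac{\pi j}{n}+O(1),\qquad\rho\to\infty .
$$
The first term forces $j=n/2$, and then the second one forces $\nu=0$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

By Theorem \ref{T3} and Corollary \ref{C3}, an active critical point is real and simple. So it extends to a smooth family of active critical points over the nearby $q$. By \eqref{dr} its critical value is a submersion to $\R$, and therefore it is regular for almost all nearby $q$.

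\begin{lemma}\label{L5}
At every point $q$ there is at most one active critical point. If $\lambda$ is such a point, then $\lambda=0$ and $F_t(p,q)=0$ for all $p$.
\end{lemma}

\begin{proof}
Suppose there are two. After a small change of $q$ both critical values are regular. By Theorem \ref{T4} the two trees have common points, so they coincide. This contradicts Lemma \ref{L2}.

Let $\lambda$ be active at a point $q\in\Omega$. By Lemma \ref{L1} it is the only pole of $R(\cdot,q)$, and this pole is simple. So \eqref{R} gives $R=u_x/(p-\lambda)$, that is, $(p-\lambda)F_x=u_xF_p$. Together with \eqref{int} this yields
\begin{equation}\label{simple}
 F_t(p,q)+\lambda F_x(p,q)=0\quad\text{for all }p .
\end{equation}
Since $\Omega$ is dense, \eqref{simple} holds for every active critical point at every $q$.

Suppose now that the critical value $c_0$ of $\lambda$ is regular, and consider the characteristic $q(c_0,t)$ of Section 4. By \eqref{simple} the polynomial $F(\cdot,q(c_0,t))$ does not depend on $t$. Hence its critical point $\lambda(c_0,t)$ is constant, and by Theorem \ref{T4} it is zero. By continuity every active critical point is zero, and \eqref{simple} becomes $F_t=0$.
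\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $q\in\Omega$. If there is an active critical point at $q$, then $F_t(\cdot,q)=0$ by Lemma \ref{L5}. If there is none, then $R(\cdot,q)$ has no poles and vanishes at infinity. In this case $F_x(\cdot,q)=0$ and $u_x(q)=0$, so again $F_t(\cdot,q)=0$ by \eqref{int}. Since $\Omega$ is dense, $U$ does not depend on $t$.

It remains to describe the stationary solutions. If $u$ is constant, then $F_x=0$ by \eqref{int}, so $U$ is constant. Otherwise write
$$
 F=G_0(H,x)+p\,G_1(H,x),\qquad H=p^2/2+u(x),
$$
where $G_0,G_1$ are polynomials in the first argument. The operator $p\partial_x-u_x\partial_p$ reverses parity in $p$, so both summands are integrals. Hence the polynomials $G_0(h,x)$ and $(h-u(x))G_1(h,x)^2$ do not depend on $x$. The second one vanishes at every value of the nonconstant function $u$. Thus $G_1=0$ and $F=G_0(H)$.
\end{proof}

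\begin{proof}[Proof of Corollary \ref{C2}]
As long as a smooth solution is strictly hyperbolic, each Riemann invariant is constant along its characteristics by \eqref{dr}. So its range does not change with time.

A bound on the critical values implies a bound on $U$. Indeed, otherwise a rescaling $F(p)\mapsto s^{-n}F(sp)$ and a passage to the limit would give a polynomial of the form \eqref{norm}, different from $p^n$, all of whose critical values vanish. But if such a polynomial has $d$ distinct roots, then it has $n-d$ critical points counted with multiplicity. So $d=1$ and the polynomial is $p^n$. The first assertion now follows from Theorem \ref{T2}(b).

For the second one, suppose that the smooth solution exists for all $t\geq0$. At the first moment when strict hyperbolicity is lost, two consecutive critical points collide, and their critical values coincide. This is impossible, since the ranges are disjoint compact sets. So the solution remains strictly hyperbolic, and it is stationary.
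\end{proof}

\section{Proof of Theorem \ref{T1}}

We first show that a bound on the force gives a bound on the integral. The argument is the usual estimate for the velocity of an action minimizer, familiar from Aubry--Mather theory.

\begin{lemma}\label{L6}
If $|u_x|\leq M$ on $S^1\times\R$, then the coefficients of every polynomial integral are bounded.
\end{lemma}

\begin{proof}
By compactness and time reversal it is enough to consider points $q=(x_1,T)$ with $T\geq1$. For $v\in\R$ minimize the action
$$
 \int_0^T\Bigl(\tfrac12(\dot x-v)^2-u(x,t)\Bigr)dt
$$
over the curves in $\R$ with $x(T)=x_1$ and free initial point. A minimizer exists, it satisfies $\ddot x=-u_x$, and $\dot x(0)=v$.

Shift its restriction to $[0,T-1]$ by an integer, which does not change the action of that part, and join the new end point to $q$ by a segment. The integer can be chosen so that the slope of the segment differs from $v$ by at most $1/2$. The oscillation of $u$ in $x$ is at most $M$, so minimality gives
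$$
 \int_{T-1}^T\tfrac12(\dot x-v)^2dt\leq\tfrac18+M .
$$
Since $|\ddot x|\leq M$, it follows that
$$
 |\dot x(T)-v|\leq C:=M+\sqrt{2M+1/4}.
$$
Apply this to $v_j=3Cj$, $j=0,\dots,n$. We get momenta $p_j$ with $|p_j-v_j|\leq C$ and
$$
 |F(p_j,q)|\leq\max_x|F(v_j,x,0)|,
$$
because $F$ is conserved along the minimizers. The $n+1$ points $p_j$ are bounded and at least $C$ apart. Lagrange interpolation now bounds the coefficients of $F(\cdot,q)$ independently of $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We normalize $F$ as in \cite{B09}. The coefficients of $p^{n+1}$, $p^n$ and $p^{n-1}$ in \eqref{int} give
$$
 (a_n)_x=0,\qquad (a_n)_t+(a_{n-1})_x=0,\qquad (a_{n-1})_t+(a_{n-2})_x=na_nu_x,
$$
where $a_{-1}=0$. Averaging over $x$ we see that $a_n$ and $a_{n-1}$ are constants, and we may take $a_n=1$. If $n=1$, then $u_x=0$ and there is nothing more to prove.

Let $n\geq2$ and put $\mu=-a_{n-1}/n$. Pass to the variables $x-\mu t$ and $p-\mu$. This preserves the form of \eqref{int}, the periodicity in $x$ and the bound on the force, and it makes $a_{n-1}$ vanish. After subtracting a function of $t$ from the potential we have $a_{n-2}=nu$. So $U$ is a solution of \eqref{sys} on the cylinder, and it is bounded by Lemma \ref{L6}. It remains to apply Theorem \ref{T2}(a) and to return to the original variables.
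\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
The force is bounded, so Theorem \ref{T1} applies. If $V$ is constant we may take $\mu=0$. Otherwise both $1$ and $\mu$ are periods of the nonconstant function $V'$, so $\mu$ is rational. In this case every polynomial integral is a polynomial in $E$ and has even degree. Conversely, every potential \eqref{wave} has the integral $E$.
\end{proof}

\section{Concluding remarks and questions}

1. In \cite{BM17} the system
$$
 w_t+(wv)_x=0,\qquad v_t+\tfrac12(w^2-3v^2)_x=0
$$
was obtained as a reduction of \eqref{sys} for integrals of degree five, and was proposed as a model for the failure of genuine nonlinearity. Since the degree is odd, Theorem \ref{T2} shows that all its bounded smooth solutions on the cylinder are constant.

2. We do not know whether the boundedness assumptions in Theorems \ref{T1} and \ref{T2} can be removed. In particular, for hyperbolic initial data with overlapping ranges of Riemann invariants, we have not excluded a solution which enters the elliptic region, stays smooth and grows without bound.

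3. It would be interesting to treat integrals which are rational in the momentum, and hence other reductions of the Benney chain. Lemma \ref{L2} fails for them, since a curve $\im F=0$ can go around a pole and return to the real axis.

\end{document}
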